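\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}{\textit{Remark}}[section]
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\As[1]{\textbf{(#1)}}
\newcommand\sss{\mathsf{s}}
\newcommand\EE{\mathsf{E}}
\newcommand\GG{\mathsf{G}}
\newcommand\dlog{\mathsf{d}}
\newcommand\E{\mathcal{E}}
\newcommand\F{\mathcal{F}}
\newcommand\rN{\sqrt{N}}
\newcommand\muN{\mu^{N}}
\newcommand\muNc{\check{\mu}^{N}}
\newcommand\muone{\mu^{[1]}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Ub{\overline{U}}

\begin{document}

\title[Diffusion of labels for logarithmic potentials]
{Diffusion of labels in finite systems of Brownian particles with logarithmic potentials}
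\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior of the labeled $N$-particle Ginibre interacting Brownian motion. The unlabeled system relaxes in $L^2$ at a rate independent of $N$. We prove that the labels relax on the time scale $N$, and we identify the limit.
In the first main theorem we show that, for a typical initial configuration and uniformly in the choice of the particles, any finite number of rescaled particles converge to independent reflecting Brownian motions in the disc. Their diffusion constant $D\in(0,1)$ is given by the variational formula for self-diffusion in the infinite system. It follows that every coloring of the particles evolves by the heat equation with the Neumann boundary condition.
In the second main theorem we find the limit of the spectrum of the labeled generator on the scale $1/N$. In particular, the spectral gap is asymptotic to $Dj^2/(2N)$, where $j$ is the first positive zero of $J_1'$.
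Both theorems are proved for planar logarithmic gases at any inverse temperature under three static assumptions, which we verify for the Ginibre ensemble.
\end{abstract}

\maketitle

\section{Introduction}\label{s:1}

Brownian particles in $\R^2$ that repel each other through the logarithmic potential, and are confined by a harmonic potential, are described by the stochastic differential equation (SDE)
\begin{align}\label{:1a}
dX_t^{N,i}=dB_t^i+\frac{\beta}{2}\Big\{-X_t^{N,i}+\sum_{j\ne i}^N\frac{X_t^{N,i}-X_t^{N,j}}{|X_t^{N,i}-X_t^{N,j}|^2}\Big\}dt\quad(1\le i\le N).
\end{align}
Here $\beta>0$. The reversible probability measure is
\begin{align}\label{:1b}
\muNc(d\mathbf{x})=\frac1{\mathcal Z}\prod_{i<j}^N|x_i-x_j|^{\beta}\,e^{-\frac\beta2\sum_i|x_i|^2}d\mathbf{x}.
\end{align}
Under $\muNc$ the particles fill the disc of radius $\rN$ with density $1/\pi$. For $\beta=2$, \eqref{:1b} is the eigenvalue distribution of the Ginibre ensemble.

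Kawamoto and Osada \cite{KO} proved for $\beta=2$ that the first $m$ particles of \eqref{:1a}, suitably labeled, converge as $N\to\infty$ to those of the infinite-dimensional SDE
\begin{align}\label{:1c}
dX_t^i=dB_t^i+\lim_{r\to\infty}\sum_{|X_t^i-X_t^j|<r,\ j\ne i}\frac{X_t^i-X_t^j}{|X_t^i-X_t^j|^2}\,dt\quad(i\in\mathbb N).
\end{align}
See \cite{OO} for general $\beta$. These approximations hold on bounded time intervals. They do not tell how a particle travels through the finite system, or how long the system takes to reach equilibrium.

Bolley, Chafa\"i and Fontbona \cite{BCF} proved that \eqref{:1a} has a spectral gap for each fixed $N$. Recently Suzuki \cite{Su} and Chafa\"i \cite{Ch} proved for $\beta=2$ that the gap on \emph{symmetric} functions equals $1$ for all $N$. Both observed that the gap $\gamma_N$ on all functions is at most of order $1/N$. We know of no earlier lower bound of this order.

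The purpose of this paper is to describe the slow motion that the symmetric functions do not see. We set
\begin{align}\label{:1d}
Y_t^{N,i}=\frac1{\rN}X_{Nt}^{N,i}.
\end{align}
In the first main theorem (Theorem~\ref{l:21}) we prove that the processes $Y^{N,i}$ become independent reflecting Brownian motions in the unit disc, with generator $\frac D2\Delta$. The statement is quenched and uniform in the labels. It thus covers the particles nearest to the origin, which are those followed in \cite{KO}, as well as the particles outside the disc. It gives Fick's law for every coloring of the particles (Corollary~\ref{l:22}).
In the second main theorem (Theorem~\ref{l:23}) we determine the limit of the low-lying spectrum. In particular,
\begin{align}\label{:1e}
\lim_{N\to\infty}N\gamma_N=\frac{D}{2}\,j^2,\qquad j=1.8411\ldots,
\end{align}
where $j$ is the first positive zero of the derivative of the Bessel function $J_1$.

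The constant $D$ is given by the classical variational formula for self-diffusion \cite{KV,DFGW,O98}, and we prove that $0<D<1$. This is at variance with \cite{O21}, where the self-diffusion matrix of \eqref{:1c} is stated to vanish; see Remark~\ref{r:2}.

The results are unconditional for $\beta=2$ (Theorem~\ref{l:24}). For other $\beta$ they hold under assumptions \As{H1}--\As{H3} below, which we do not verify. Throughout, the unlabeled initial configuration is sampled from equilibrium.

For the simple exclusion process, the diffusion of color was derived by Quastel \cite{Q}, and the convergence of finite-volume diffusion constants by Landim, Olla and Varadhan \cite{LOV} and Jara \cite{J}. These works use a product invariant measure. Here the force is singular and not integrable, the droplet has no wall, and its boundary condition has to come out of the proof.

Our argument has two parts. In the first, we exchange neighboring particles along paths adapted to the configuration, and compare the dynamics with random transpositions \cite{DS,DSC}. The use of exchanges to bound self-diffusion from below goes back to \cite{Sp,O98}, and the use of moment bounds on resistances is familiar from random conductance models \cite{ADS}. The comparison works only on an event of probability $1/2$. The gap on symmetric functions removes this restriction, and we obtain a Nash inequality for the labels.

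In the second part, we identify the limit by two-scale convergence \cite{Al}. For this we need to approximate Sobolev functions of the infinite system by local ones, a problem studied for unlabeled dynamics in \cite{KOT}. We give a direct proof. It averages conditional expectations over the radius, as in \cite{GGM}, and it uses that boundary terms stay bounded in dimension two, as in \cite{HS}.

Section~\ref{s:2} contains the assumptions and the statements. The two parts of the argument occupy Sections~\ref{s:3} and~\ref{s:4}, and they are combined in Section~\ref{s:5}. In Section~\ref{s:6} we treat the Ginibre ensemble.

\section{Set up and the main theorems}\label{s:2}

\subsection{Finite-particle systems}
We identify $\R^2$ with $\mathbb C$. We write $B(a,r)$ for the open disc, and set $S_r=B(0,r)$ and $U=S_1$. Let $\upsilon$ be the uniform probability on $U$, and let $\mathfrak p$ be the nearest-point projection onto $\Ub$. The letters $C,c$ denote positive constants independent of $N$, and $N$ is always taken large.

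Let $O_N$ be the set of $N$-tuples of distinct points. From every $\mathbf x\in O_N$, SDE \eqref{:1a} has a unique solution, which stays in $O_N$ for all time \cite{BCF}. Its law is denoted by $P_{\mathbf x}$. We write $E^N$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the expectation, the inner product and the norm in $L^2(\muNc)$. The Dirichlet form is
\[
\E^N(F)=\tfrac12E^N|\nabla F|^2,\qquad \mathcal D^N=\{F\in H^1_{\rm loc}(O_N);\ F,|\nabla F|\in L^2(\muNc)\}.
\]
The usual truncation and cut-off arguments show that $C_0^\infty(O_N)$ is a core. The process $\mathbf Y^N$ in \eqref{:1d} corresponds to the form $Q^N=N\E^N$. Let $A^N\ge0$ be the associated operator and $T_t=e^{-tA^N}$. The spectral gap of $A^N$ is $N\gamma_N$.

We identify a configuration $\sss=\sum_i\delta_{x_i}$ with its support, and denote its law by $\muN$. We write $\langle F,G\rangle_\sss$ for the average of $FG$ over the $N!$ labelings of $\sss$, and $\|F\|_\sss$ for the corresponding norm. The symmetrization of $F$ is $\Pi F=\langle F,1\rangle_\sss$.

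A function is \emph{$m$-tagged} if it is symmetric in $x_{m+1},\dots,x_N$. A $1$-tagged function is written as $F(x,\sss)$, where $x=x_1\in\sss$. For $\varphi\in C(\Ub^m)$ we set
\[
\varphi^N(\mathbf x)=\varphi\big(\mathfrak p(x_1/\rN),\dots,\mathfrak p(x_m/\rN)\big).
\]

\subsection{Assumptions}
Let $\rho^{N,n}$ be the correlation functions of $\muN$. We assume:

\smallskip\noindent
\As{H1} There is a translation and rotation invariant point process $\mu$ of intensity $1/\pi$, with correlation functions $\rho^n$, such that the following hold.
\begin{itemize}
\item[(1)] $\rho^{N,n}\le C^n$, and $\rho^{N,n}(x_1,\dots,x_n)\le C^n|x_1-x_2|^\beta$ for $n\ge2$.
\item[(2)] For each $r<1$, $\rho^{N,n}(a+x_1,\dots,a+x_n)\to\rho^n(x_1,\dots,x_n)$ locally uniformly in the $x_i$, and uniformly in $|a|\le r\rN$.
\item[(3)] The Janossy densities $j_R^n$ of $\mu$ on $S_R$ are continuous and positive at distinct points of $\overline{S_R}$.
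\end{itemize}

\smallskip\noindent
\As{H2} $\Var F\le C\E^N(F)$ for all symmetric $F\in\mathcal D^N$.

\smallskip
Fix a smooth radial probability density $\eta$ supported in $S_1$, and let $\eta_\ell=\ell^{-2}\eta(\cdot/\ell)$. We set $K(x)=x/|x|^2$, $\Psi_\ell=\eta_\ell*\log|\cdot|$ and $K_\ell=\nabla\Psi_\ell$. By Newton's theorem, $\Psi_\ell=\log|\cdot|$ outside $S_\ell$. The smoothed electric field is
\[
\EE_\ell=K_\ell*(\sss-\sigma_N),\qquad\sigma_N=\pi^{-1}1_{S_{\rN}}\,dx.
\]
Our last assumption is:

\smallskip\noindent
\As{H3} The following hold.
\begin{itemize}
\item[(1)] For each $\ell$ and each $r<1$, $\sup_{|x|\le r\rN}|E^N\EE_\ell(x)|\to0$.
\item[(2)] For each $\epsilon,M>0$ there is $\ell_0$ such that, for all $\ell\ge\ell_0$, $a\in\R^2$ and $N$,
\[
\muN\Big(\sup_{B(a,\ell)}|\EE_\ell|>\epsilon\ell\Big)\le e^{-M\ell^2}.
\]
\item[(3)] There is $c_0$ such that $\muN(\max_i|x_i|>\rN+c_0\sqrt{\log N})\to0$.
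\end{itemize}

\subsection{The self-diffusion constant}\label{s:23}
We consider pairs $(x,\sss)$ with $x\in\sss$, under the Campbell measure $\muone(dx\,d\sss)=\sss(dx)\mu(d\sss)$. A \emph{field} $v$ assigns a vector $v_y(x,\sss)\in\R^2$ to each $y\in\sss$, and $v\cdot w=\sum_yv_y\cdot w_y$. The gradient $\nabla F=(\nabla_yF)_{y\in\sss}$ is a field; its component at $y=x$ moves the tagged particle. For $e\in\R^2$, let $\bar e$ be the field equal to $e$ at $y=x$ and to $0$ elsewhere.

A function or a field is \emph{stationary} if it is invariant under simultaneous translations of $x$ and $\sss$. Its mean under the Palm measure $\mu_0$ is denoted by $E_0$.

Let $\mathcal C$ consist of the stationary functions $\chi(x,\sss)=h(\sum_{y\in\sss,\,y\neq x}\delta_{y-x})$, where $h$ is bounded, depends only on a bounded region, is smooth in the positions of the particles, and has $|\nabla_yh|$ uniformly bounded. We define
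\begin{align}\label{:2a}
D=\inf_{\chi\in\mathcal C}E_0|\bar e+\nabla\chi|^2\qquad(|e|=1).
\end{align}
By rotation invariance $D$ does not depend on $e$. Let $J_e$ be the component of $\bar e$ orthogonal to $\{\nabla\chi;\chi\in\mathcal C\}$ in $L^2(\mu_0)$. Then
\begin{align}\label{:2b}
E_0[J_e\cdot\nabla\chi]=0\quad(\chi\in\mathcal C),\qquad E_0[J_e\cdot\bar{e}']=E_0[J_e\cdot J_{e'}]=D\,e\cdot e'.
\end{align}

\subsection{Main theorems}
Let $E^D_{\mathbf y}$ be the expectation for $m$ independent reflecting Brownian motions in $\Ub$ with generator $\frac D2\Delta$, started at $\mathbf y\in\Ub^m$. Let $P_t$ be their semigroup.

\begin{thm}\label{l:21}
Assume \As{H1}--\As{H3}. Then $0<D<1$. For each $m$ and each bounded continuous function $\Phi$ on $C([0,\infty);(\R^2)^m)$,
\[
\max_{i_1,\dots,i_m}\Big|E_{\mathbf x}\big[\Phi(Y^{N,i_1},\dots,Y^{N,i_m})\big]-E^D_{(\mathfrak p(x_{i_k}/\rN))_{k=1}^m}[\Phi]\Big|\longrightarrow0
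\]
in $\muNc$-probability. The maximum is over all $m$-tuples of distinct labels.
\end{thm}

\begin{cor}\label{l:22}
Assume \As{H1}--\As{H3}. For $t>0$ and $\varphi\in C_b(\R^2)$,
\[
\sup_{\mathbf c\in[-1,1]^N}E_{\mathbf x}\Big|\frac1N\sum_{i=1}^Nc_i\big\{\varphi(Y_t^{N,i})-P_t\varphi(\mathfrak p(Y_0^{N,i}))\big\}\Big|^2\longrightarrow0
\]
in $\muNc$-probability.
\end{cor}

Thus the density of color solves $\partial_tu=\frac D2\Delta u$ with the Neumann boundary condition, however the colors $c_i$ are chosen in view of the initial configuration.

Let $\Sigma$ be the set of all finite sums, with repetition, of Neumann eigenvalues of $-\frac D2\Delta$ on $U$.

\begin{thm}\label{l:23}
Assume \As{H1}--\As{H3}. Then \eqref{:1e} holds. Moreover, every finite limit point of a sequence $e_N\in\operatorname{spec}A^N$ belongs to $\Sigma$, and $\dist(e,\operatorname{spec}A^N)\to0$ for each $e\in\Sigma$.
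\end{thm}

\begin{thm}\label{l:24}
If $\beta=2$, then \As{H1}--\As{H3} hold with $\mu$ the Ginibre point process.
\end{thm}

\begin{rem}
By \eqref{:1e}, the best constant in $\Var F\le C_NE^N|\nabla F|^2$ for the labeled Ginibre ensemble satisfies $C_N\sim N/(Dj^2)$. The bound given in \cite{Ch} is $C_N\ge(N+1)/4$.
\end{rem}

\begin{rem}\label{r:2}
Theorem~1.1 of \cite{O21} states that the tagged particles of \eqref{:1c} are sub-diffusive. Under the standard identification of \eqref{:2a} with the self-diffusion constant of \eqref{:1c}, that statement is incompatible with $D>0$. We use nothing from \cite{O21}, and we do not examine its proof. Our proof of $D>0$ (Lemma~\ref{l:41}) uses only the finite-dimensional inequality of Proposition~\ref{l:34}\,(1) and the convergence of correlation functions.
\end{rem}

\section{Exchange of particles}\label{s:3}

We assume \As{H1}--\As{H3} in Sections \ref{s:3}--\ref{s:5}. Let $\Lambda=\mathbb Z^2\cap\overline{S_{\rN}}$.

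\subsection{Exchange of two particles}
Suppose that $r>\ell$ and that $|\EE_\ell|\le\ell/16$ on $\partial B(b,r)$. The flux of $\EE_\ell$ through this circle is $2\pi\int1_{B(b,r)}*\eta_\ell\,d(\sss-\sigma_N)$. Hence
\begin{align}\label{:3a}
\sss(B(b,r-\ell))\le(r+\ell)^2+r\ell.
\end{align}
If $r=2\ell$, $|b|\le\rN$ and $\ell\le\rN$, then $\sigma_N(B(b,\ell))\ge\ell^2/4$, and we also obtain
\begin{align}\label{:3b}
\sss(B(b,3\ell))\ge\ell^2/8.
\end{align}

For integers $k\ge8$ and $\ell\ge1$, we call $a\in\Lambda$ \emph{$(k,\ell)$-regular} if $|\EE_\ell|\le\ell/16$ on $B(a,10k\ell)$. By \As{H3}(2), for each $M$ and all $\ell\ge\ell_0(M)$,
\begin{align}\label{:3c}
\muN(a\text{ is not $(k,\ell)$-regular})\le Ck^2e^{-M\ell^2}.
\end{align}

Let $\Lambda'\subset\Lambda$. We define two events.
\begin{itemize}
\item $\mathsf A_{ij}$: there is a $(k,\ell)$-regular $a\in\Lambda'$ with $x_i,x_j\in B(a,k\ell)$.
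\item $\mathsf B_{ij}$: $|x_i-x_j|\le2k\ell$, both points are at distance less than $(k+2)\ell$ from $\Lambda'$, and each of $B(x_i,3k\ell)$ and $B(x_j,3k\ell)$ contains at most $40k^2\ell^2$ particles.
\end{itemize}
Let $\tau_{ij}F$ denote $F$ with $x_i$ and $x_j$ exchanged.

\begin{lem}\label{l:31}
There is $C$, independent of $k,\ell,\Lambda'$ and $N$, such that for $F\in\mathcal D^N$
\[
E^N[(F-\tau_{ij}F)^2;\mathsf A_{ij}]\le e^{C\ell^2k\log k}\,E^N[|\nabla_iF|^2+|\nabla_jF|^2;\mathsf B_{ij}].
\]
\end{lem}

\begin{proof}
We may take $F\in C_0^\infty(O_N)$. Write $x_i=b+w$ and $x_j=b-w$. For $s\in[-1,1]$ and $t\in[1/k,2/k]$, set
\[
\gamma=s+\sqrt{-1}\,t(1-|s|).
\]
Let $\Theta_{s,t}$ replace $(x_i,x_j)$ by $(b+\gamma w,b-\gamma w)$. This map is linear, with Jacobian $|\gamma|^2\in[1/(2k^2),1]$. It is the identity for $s=1$ and the exchange for $s=-1$.

Let $\mathbf x\in\mathsf A_{ij}$. The two moving points stay in the closed $2\ell$-neighborhood $\mathbb T$ of the segment $[x_i,x_j]$. By \eqref{:3a} with $b=a$ and $r=6k\ell$, we have $\Theta_{s,t}\mathbf x\in\mathsf B_{ij}$. Let $p$ be the density of $\muNc$. We claim that
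\begin{align}\label{:3d}
\inf_sp(\Theta_{s,t}\mathbf x)\ge e^{-C\ell^2k\log k}p(\mathbf x)\quad\text{for at least half of the $t\in[1/k,2/k]$}.
\end{align}
Call a particle \emph{near} if it is within $3\ell$ of the segment, and \emph{far} otherwise. We cover the near region by at most $2k+1$ discs of radius $4\ell$ and use \eqref{:3a}. This shows that there are $n\le Ck\ell^2$ near particles.

We first treat the far particles and the confinement. Let $\zeta(y)=|y|^2/2-(\log|\cdot|*\sigma_N)(y)$. For $y\in\mathbb T$,
\begin{align*}
\sum_{z\text{ far}}\log|y-z|-\frac{|y|^2}2={}&\Psi_\ell*(\sss-\sigma_N)(y)+(\Psi_\ell-\log|\cdot|)*\sigma_N(y)\\
&-\sum_{z\text{ near}}\Psi_\ell(y-z)-\zeta(y).
\end{align*}
On $\mathbb T$, the first three terms oscillate by at most $Ck\ell^2$, $C\ell^2$ and $Cn\log k$, respectively. Since $\nabla\zeta(y)=(1-N/|y|^2)_+\,y$, the function $\zeta$ is convex, and $|\nabla\zeta|\le Ck\ell$ on $\mathbb T$. Therefore
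\[
\zeta(b+\gamma w)+\zeta(b-\gamma w)\le\zeta(b+sw)+\zeta(b-sw)+Ck\ell^2\le\zeta(x_i)+\zeta(x_j)+Ck\ell^2.
\]
Thus the far particles and the confinement lower $\log p$ by at most $C\ell^2k\log k$. The interaction of $x_i$ with $x_j$ contributes $\beta\log|\gamma|\ge-C\log k$.

Next let $b+zw$ be another near particle. It contributes the factor $(|\gamma^2-z^2|/|1-z^2|)^\beta$. The points $\pm\gamma$ lie on the rhombus with vertices $\pm1$ and $\pm\sqrt{-1}\,t$. Each side of it lies on a line through $1$ or $-1$ with slope $\pm t$. Hence
\[
\min_\pm|z\pm\gamma|\ge\dist(z,\{1,-1\})\,\varpi_t(z),
\]
where
\[
\varpi_t(z)=\prod_{\kappa,\kappa'=\pm1}|\sin(\arg(z-\kappa)+\kappa'\arctan t)|.
\]
We also have $\max_\pm|z\pm\gamma|\ge(1+|z|)/(4k)$ and $|1-z^2|\le(1+|z|)\dist(z,\{1,-1\})$. The factor is therefore at least $(\varpi_t(z)/4k)^\beta$. The mean of $-\log\varpi_t(z)\ge0$ over $t$ is at most $C\log k$, uniformly in $z$. We sum over the near particles and apply Markov's inequality to obtain \eqref{:3d}.

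For every $t$, $(F-\tau_{ij}F)^2(\mathbf x)\le Ck^2\ell^2\int(|\nabla_iF|^2+|\nabla_jF|^2)(\Theta_{s,t}\mathbf x)\,ds$. We multiply by $p(\mathbf x)$ and average over the $t$ in \eqref{:3d}. We then enlarge the integral to all $t$, integrate in $\mathbf x$, and change variables by $\Theta_{s,t}$. This gives the lemma.
\end{proof}

For $x,y\in\sss$, let $(x\,y)$ be the operation that exchanges the labels located at $x$ and $y$. We set $d(x,y)=\|F-F\circ(x\,y)\|_\sss$. For a constant $c_1$, define the resistance
\[
r(x,y)=\inf\big\{e^{c_1\ell^2k\log k};\ x,y\in B(a,k\ell)\text{ for some $(k,\ell)$-regular }a\in\Lambda\big\}.
\]
For fixed $i$, at most $40k^2\ell^2$ of the events $\mathsf B_{ij}$ occur. Hence we can sum Lemma~\ref{l:31} over $i,j,k$ and $\ell$ if $c_1$ is large. We fix such a $c_1$ and obtain
\begin{align}\label{:3e}
E^N[\mathbb D]\le C\E^N(F),\qquad\text{where }\ \mathbb D(\sss)=\sum_{\{x,y\}\subset\sss}\frac{d(x,y)^2}{r(x,y)}.
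\end{align}

\subsection{Comparison with random transpositions}
Let $\lambda\in\{4,2,1,\frac12,\dots\}$ with $\lambda\ge N^{-1/4}$. Take the Voronoi partition of $\R^2$ generated by a fixed maximal $\lambda$-separated subset of $\Ub$, and dilate it by $\rN$. We call the resulting sets \emph{$\lambda$-cells}. For $\lambda=4$ there is a single cell.

Let $\Pi_\lambda$ average a function over the permutations of the particles inside each cell. In particular $\Pi_4=\Pi$.

We recall a fact from \cite{DS}. On the irreducible representation of $\mathfrak S_n$ with rows $n_1\ge n_2\ge\cdots$, the operator $\sum_{i<j}(1-\tau_{ij})$ is the scalar
\begin{align}\label{:3f}
\binom n2-\frac12\sum_qn_q(n_q+1-2q)\ \ge\ \frac{n(n-n_1)}2.
\end{align}
Its least nonzero value is $n$. The averages over different cells are commuting projections. Hence
\begin{align}\label{:3g}
\|F-\Pi_\lambda F\|_\sss^2\le W_\lambda:=\sum_{\text{cells }V}\frac1{2\sss(V)}\sum_{\{x,y\}\subset\sss\cap V}d(x,y)^2.
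\end{align}

\begin{lem}\label{l:32}
There is an event $\GG$ with $\muN(\GG)\ge1/2$ on which, for all $\lambda$ as above and all $F$, each $\lambda$-cell contains at least $c\lambda^2N$ particles and
\[
W_\lambda\le C\lambda^{1/3}N\,\mathbb D.
\]
\end{lem}

\begin{proof}
For $a\in\Lambda$, let $\iota(a)$ be the particle nearest to $a$. Let $\ell_a$ be the least $\ell$ such that $a$ is $(8,\ell)$-regular, and set $R_a=\exp\{(8c_1\log8+1)\ell_a^2\}$. For $x\in\sss$, let $a(x)$ be the nearest point of $\Lambda$, and let $n_a=\#\{x;a(x)=a\}$. We define $\GG$ by the following conditions.
\begin{itemize}
\item[(i)] $\max_i|x_i|\le\rN+c_0\sqrt{\log N}$, and each $\lambda$-cell contains at least $c\lambda^2N$ particles.
\item[(ii)] $\sum_aR_a^2\le CN$ and $\sum_an_a^3\le CN$.
\item[(iii)] $r(x,\iota(a(x)))\le N^{1/2}$ for every particle $x\ne\iota(a(x))$.
\end{itemize}

Each cell contains a disc of radius $\lambda\rN/2$ centered in $\overline{S_{\rN}}$. Hence (i) has probability tending to one, by \As{H3} and \eqref{:3b} with $\ell=\lambda\rN/6$.

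By \eqref{:3c}, $E^NR_a^2\le C$. By \As{H1}(1), $E^Nn_a^3\le C$ unless $a$ is one of the $O(\rN)$ boundary points of $\Lambda$. For those points, the expectation of $n_a^3$ on (i) is $O(\log^3N)$. Thus (ii) holds with probability at least $3/4$ if $C$ is large.

For (iii), fix $k$ with $c_1c_0^2k^{-1}\log k<1/2$, and let $\ell=\lceil(c_0\sqrt{\log N}+3)/k\rceil$. By \eqref{:3c} with $M$ large, all points of $\Lambda$ are $(k,\ell)$-regular with probability tending to one. On (i), both $x$ and $\iota(a(x))$ lie in $B(a(x),k\ell)$, and (iii) follows. Hence $\muN(\GG)\ge1/2$.

We now work on $\GG$. By (ii), $\ell_a\le\rN$, so that $|\iota(a)-a|<3\ell_a$ by \eqref{:3b}. If $|a'-a|\le2$, then $\iota(a')\in B(a,8\ell_a)$, and hence $r(\iota(a),\iota(a'))\le e^{-\ell_a^2}R_a$. Let
\[
g(a)=\sum_{a'\in\Lambda,\,|a'-a|\le2}d(\iota(a),\iota(a')).
\]
For each particle $x$ we have $\sum_{a;\iota(a)=x}e^{-\ell_a^2}\le\sum_ae^{-|a-x|^2/9}\le C$. Hence $\sum_ag(a)^2/R_a\le C\mathbb D$. H\"older's inequality and (ii) give
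\begin{align}\label{:3h}
\|g\|_{l^{4/3}}^2\le CN^{1/2}\,\mathbb D.
\end{align}

Let $y_0,\dots,y_n$ be distinct particles. Then $(y_0\,y_n)$ is a product of the transpositions $(y_{q-1}\,y_q)$, each used at most twice. Hence $d(y_0,y_n)\le2\sum_qd(y_{q-1},y_q)$. By erasing loops, the same bound holds for any sequence of particles.

Let $b$ be the center of a cell, and call the points of $\Lambda\cap B(b,\lambda\rN)$ hubs. There are at least $c\lambda^2N$ hubs. If $x$ is a particle of the cell, then $|a(x)-b|\le3\lambda\rN$. We join $a(x)$ to a hub by a segment and round both coordinates toward zero. This gives a path in $\Lambda$ with steps of length at most $2$. The fraction of the hubs whose path visits a given point $a'$ is at most $C/(1+|a(x)-a'|)$.

We join two particles $x,y$ of the cell through a hub and average over the hub. This yields $d(x,y)\le C\{h(x)+h(y)\}$, where
\[
h(x)=d(x,\iota(a(x)))+I(a(x)),\qquad I(a)=\sum_{|a'-a|\le6\lambda\rN}\frac{g(a')}{1+|a-a'|}.
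\]
The kernel of $I$ has $l^{12/7}$-norm at most $C(\lambda\rN)^{1/6}$. From (ii), (iii), Young's inequality and \eqref{:3h}, we obtain
\begin{align*}
W_\lambda\le C\sum_xh(x)^2&\le CN^{1/2}\mathbb D+C\|n\|_{l^3}\|I\|_{l^3}^2\\
&\le C\{N^{1/2}+N^{1/3}(\lambda\rN)^{1/3}N^{1/2}\}\mathbb D.
\end{align*}
Since $\lambda\ge N^{-1/4}$, this proves the lemma.
\end{proof}

\subsection{Functional inequalities for the labels}
The next lemma allows us to ignore the complement of $\GG$.

\begin{lem}\label{l:33}
For $F\in\mathcal D^N$,
\begin{align}
\label{:3i}\|F\|&\le2E^N[\|F\|_\sss;\GG]+C\E^N(F)^{1/2},\\
\label{:3j}\|F\|&\le2E^N[\|\Pi_\lambda F\|_\sss;\GG]+C\lambda^{1/6}Q^N(F)^{1/2}.
\end{align}
\end{lem}
\begin{proof}
The function $g=\|F\|_\sss$ is symmetric, $\|g\|=\|F\|$, and $\E^N(g)\le\E^N(F)$. We have $\|g\|\le E^Ng+(\Var g)^{1/2}$ and $\muN(\GG)E^Ng\le E^N[g;\GG]+(\Var g)^{1/2}$. Thus \As{H2} gives \eqref{:3i}. Combining it with \eqref{:3g}, Lemma~\ref{l:32} and \eqref{:3e}, we obtain \eqref{:3j}.
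\end{proof}

By \As{H1}, the law of $x_1/\rN$ converges to $\upsilon$. By \As{H2}, the variance of $N^{-1}\sum_i\varphi(x_i/\rN)$ tends to zero for Lipschitz $\varphi$. Hence the law of $(x_1,\dots,x_m)/\rN$ converges to $\upsilon^m$.

We say that $m$-tagged functions $F_N$ converge \emph{weakly} to $f\in L^2(\upsilon^m)$ if $\|F_N\|$ is bounded and $\langle F_N,\varphi^N\rangle\to\int f\varphi\,d\upsilon^m$ for all $\varphi\in C(\Ub^m)$. Every bounded sequence has a weakly convergent subsequence. We set
\[
\|F\|_*=\|\Pi|F|\|,\qquad \mathcal T=\frac1N\sum_{i<j}(1-\tau_{ij}).
\]

\begin{prop}\label{l:34}
\thetag1 $\Var F\le CQ^N(F)$ for all $F\in\mathcal D^N$.\\
\thetag2 If $F\in\mathcal D^N$ and $\mathcal TF=\theta F$, then $\theta\|F\|^2\le CQ^N(F)$.\\
\thetag3 If $F$ is $m$-tagged, then $\|T_tF\|\le C_m(1+t^{-6m})\|F\|_*$.\\
\thetag4 If $m$-tagged functions $F_N$ converge weakly to $0$ and $Q^N(F_N)$ is bounded, then $\|F_N\|\to0$.
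\end{prop}

\begin{proof}
(1) Apply \eqref{:3j} with $\lambda=4$ to $F-\Pi F$, and \As{H2} to $\Pi F$.

(2) We have $\theta\|F\|_\sss^2=\langle F,\mathcal TF\rangle_\sss=W_4$ and $\theta\le N$. Multiply \eqref{:3i} by $\sqrt\theta$, and use Lemma~\ref{l:32} and \eqref{:3e}.

(3) For $m$-tagged $F$, $\Pi_\lambda F$ is the conditional expectation of $F$ under the uniform labeling of $\sss$, given the cells that contain $x_1,\dots,x_m$. On $\GG$, each product $V$ of $m$ cells has probability at least $(c\lambda^2)^m$. Hence, on $\GG$,
\begin{align}\label{:3k}
\|\Pi_\lambda F\|_\sss\le C\lambda^{-m}\sum_V|\langle F,1_V\rangle_\sss|\le C\lambda^{-m}\Pi|F|.
\end{align}
Let $\|F\|_*=1$ and $u(t)=\|T_tF\|^2$. Since $T_t$ preserves positivity and commutes with $\Pi$, we have $\|T_tF\|_*\le1$. Also $u\le N^m$, because $|F|\le N^m\Pi|F|$. From \eqref{:3j}, \eqref{:3k} and $u'=-2Q^N(T_tF)$ we obtain
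\[
u\le C\lambda^{-2m}-C\lambda^{1/3}u'.
\]
When $u$ exceeds a large constant, we take $\lambda\in[u^{-1/(4m)},2u^{-1/(4m)})$, which is an allowed value. This gives $u'\le-cu^{1+1/(12m)}$. Hence $u(t)\le C(1+t^{-12m})$.

(4) Let $\varphi$ be Lipschitz. The symmetric function $\langle F_N,\varphi^N\rangle_\sss$ has energy $\E^N=O(1/N)$, and its mean tends to zero. By \As{H2} it tends to zero in $L^2$. For fixed $\lambda$ and $V$, we can make $\limsup_N\|1_V-\varphi^N\|$ arbitrarily small by the choice of $\varphi$. Hence $E^N|\langle F_N,1_V\rangle_\sss|\to0$. By \eqref{:3j} and \eqref{:3k}, $\limsup_N\|F_N\|\le C\lambda^{1/6}$. We let $\lambda\to0$.
\end{proof}

\section{Homogenization of the tagged particle}\label{s:4}

A stationary function is \emph{local} if, for some $R$, it depends only on the particles in $B(x,R)$ and is bounded by a polynomial in their number. For a local field we also require that the components outside $B(x,R)$ vanish.

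By \As{H1}(1), (2) and the series of the Janossy densities in terms of the correlation functions, these densities converge uniformly in the bulk. Hence, for local stationary $w$ and $r<1$,
\begin{align}\label{:4a}
\Big|E^N[\varphi(x_1/\rN)\,w]-E_0[w]\int\varphi\,d\upsilon\Big|\le o(1)\|\varphi\|_{L^1},
\end{align}
uniformly in $\varphi$ supported in $S_r$.

It follows that every sequence of $1$-tagged functions $G_N$ bounded in $L^2(\muNc)$ has, along a subsequence, a \emph{two-scale limit} $G\in L^2(\upsilon\times\mu_0)$. This means that
\[
E^N[\varphi(x_1/\rN)\,w\,G_N]\to\int\varphi\,E_0[wG]\,d\upsilon
\]
for all $\varphi\in C_0(U)$ and all local stationary $w$. The norm of $G$ is at most $\liminf\|G_N\|$. The same holds for fields.

\subsection{The upper bound}
Let $\mathbf e_1,\mathbf e_2$ be the standard basis. For $\alpha=1,2$, choose $\chi_n^\alpha\in\mathcal C$ such that $\bar{\mathbf e}_\alpha+\nabla\chi_n^\alpha\to J_{\mathbf e_\alpha}$ in $L^2(\mu_0)$. For $f\in C_0^\infty(\R^2)$ we set
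\begin{align}\label{:4b}
F_N^n=f(x_1/\rN)+\frac1{\rN}\sum_\alpha\partial_\alpha f(x_1/\rN)\,\chi_n^\alpha.
\end{align}

\begin{lem}\label{l:41}
We have $\lim_n\lim_NQ^N(F_N^n)=\frac D2\int|\nabla f|^2d\upsilon$. Moreover, $0<D<1$.
\end{lem}
\begin{proof}
We have $\rN\nabla F_N^n=\sum_\alpha\partial_\alpha f\,(\bar{\mathbf e}_\alpha+\nabla\chi_n^\alpha)+O(N^{-1/2})$. This field is bounded in $L^4(\muNc)$ by \As{H1}(1). Also $\muNc(|x_1|>r\rN)\to1-r^2$. Thus \eqref{:4a} and \eqref{:2b} give the first claim.

We apply Proposition~\ref{l:34}\,(1) to $F_N^n$. In the limit, $\Var_\upsilon f\le CD\int|\nabla f|^2d\upsilon$. Hence $D>0$.

If $D=1$, then $E_0[\bar e\cdot\nabla\chi]=0$ for all $\chi\in\mathcal C$. Take $h=n\tanh(n^{-1}\int\psi\,d\sss)$ with $\psi\in C_0^\infty(\R^2)$, and let $n\to\infty$. This gives $\int\nabla\psi(y)\rho^2(0,y)dy=0$, so that $\rho^2(0,\cdot)$ is constant. That contradicts \As{H1}(1), (3).
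\end{proof}

\subsection{The logarithmic derivative}
For $y\in\sss$ we set
\[
b_0(y)=\beta\sum_{z\ne y}(K-K_1)(y-z),\qquad b_n(y)=\beta\sum_z(K_{2^{n-1}}-K_{2^n})(y-z)\quad(n\ge1).
\]
The function $b_n(y)$ depends only on the particles within distance $2^n$ of $y$. We have $K_\ell*\sigma_N(y)=y$ for $|y|\le\rN-\ell$. Hence, for $|x_i|\le\rN-2^n$,
\begin{align}\label{:4c}
\nabla_i\log p=\sum_{q\le n}b_q(x_i)+\beta\EE_{2^n}(x_i),
\end{align}
where $p$ is the density of $\muNc$.

Applying \As{H2} to the square and the fourth power of a centered symmetric function $h$, we obtain $\|h\|_{L^8}\le C\|\nabla h\|_{L^8}$. For $\ell\ge1$ we have $|\nabla K_\ell|+|\nabla^2K_\ell|\le C(\ell+|\cdot|)^{-2}$. By \As{H1}(1) and Minkowski's inequality, $\sum_{z\in\sss}(\ell+|y-z|)^{-4}$ has $L^4$-norm at most $C\ell^{-2}$. Hence the centered variables $\EE_\ell(y)$ and $\nabla\EE_\ell(y)$ have $L^8$-norm at most $C/\ell$. Sobolev's inequality and \As{H3}(1) then give, for $r<1$,
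\begin{align}\label{:4d}
\limsup_N\sup_{|a|\le r\rN}\Big\|\sup_{B(a,1)}|\EE_\ell|\Big\|_{L^8(\muN)}\le\frac C\ell.
\end{align}
In the bulk, $b_n=\beta(\EE_{2^{n-1}}-\EE_{2^n})$. Therefore
\begin{align}\label{:4e}
\Big\|\sup_{B(a,1)}|b_n|\Big\|_{L^8(\mu)}\le C2^{-n}\qquad(n\ge1).
\end{align}
By \As{H1}(1), $b_0$ is locally square integrable for $\muone$. We set $\dlog=\sum_{n\ge0}b_n$.

Let $\F_R$ be the $\sigma$-field generated by $x$ and $\sss\cap S_R$. A \emph{sector} of $S_R$ is the space of $n$-tuples of distinct points of $S_R$, for a given $n$, the first point being $x$. A \emph{test field} is an $\F_R$-measurable field with components in $S_R$ only, which is smooth and compactly supported in one sector and vanishes outside that sector. Test fields span a dense subspace of the fields in $L^2(\muone)$.

For a test field $v$, let $\delta v=\sum_y(\operatorname{div}_yv_y+\dlog(y)\cdot v_y)$. We call $\omega$ the \emph{weak gradient} of a bounded function $G$ if
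\begin{align}\label{:4f}
\int G\,\delta v\,d\muone=-\int\omega\cdot v\,d\muone\qquad\text{for all test fields }v.
\end{align}

Integration by parts for $\muNc$, together with \eqref{:4c} and \eqref{:4d}, shows that the constant $1$ has weak gradient $0$. Equivalently, the density $j_R$ on each sector is in $H^1_{\rm loc}$, and
\begin{align}\label{:4g}
\nabla_yj_R=E[\dlog(y)|\F_R]\,j_R.
\end{align}
Consequently, suppose that a bounded function depends only on a bounded region, is in $H^1_{\rm loc}$ on the sectors of all large discs, and has gradient in $L^2(\muone)$. Then this gradient is its weak gradient. Indeed, one uses \eqref{:4g} in a large disc, with a cut-off in those variables that $v$ does not move.

\subsection{Approximation by local functions}

\begin{prop}\label{l:42}
Let $G$ be bounded and vanish for $|x|\ge1$. If $G$ has a weak gradient $\omega\in L^2(\muone)$, then $\int J_e\cdot\omega\,d\muone=0$.
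\end{prop}

\begin{proof}
Call a bounded function \emph{admissible} if it vanishes for $|x|\ge2$ and has a weak gradient in $L^2(\muone)$ that is orthogonal to $J_e$. By \eqref{:4f} and weak compactness, we have:

\smallskip
$(*)$ A bounded a.e.\ limit of admissible functions, whose gradients are bounded in $L^2(\muone)$, is admissible.

\smallskip\noindent
\emph{Step 1. Local functions.}
Let $u$ be bounded and smooth, with uniformly bounded $|\nabla_yu|$. Suppose that $u$ depends only on a bounded region and vanishes for $|x|\ge2$. The integral $\chi$ of all translates of $u$ belongs to $\mathcal C$, and $\int J_e\cdot\nabla u\,d\muone=\pi^{-1}E_0[J_e\cdot\nabla\chi]=0$. Hence $u$ is admissible.

Now let $u$ be bounded, $\F_R$-measurable and zero for $|x|\ge1$. Suppose that $u$ is in $H^1_{\rm loc}$ on the sectors of all large discs, and that $\nabla u\in L^2(\muone)$. We show that $u$ is admissible.

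Take Lipschitz functions $\psi,\vartheta$ with values in $[0,1]$. Let $\psi=1$ on $S_{R+1}$ and $\psi=0$ off $S_{R+2}$, and let $\vartheta=1$ on $[0,1]$ and $\vartheta=0$ on $[2,\infty)$. We set
\[
\kappa_\epsilon=\min_{y\ne z\in\sss}\{1-\psi(y)\psi(z)\vartheta(|y-z|/\epsilon)\}.
\]
Then $\kappa_\epsilon\to1$ a.e.\ as $\epsilon\to0$, and $|\nabla\kappa_\epsilon|\le C/\epsilon$. On $\{|x|<1\}$, the gradient $\nabla\kappa_\epsilon$ vanishes outside a set of $\muone$-measure $O(\epsilon^2)$. By $(*)$, it suffices to treat $\kappa_\epsilon u$.

Where $\kappa_\epsilon>0$, the particles in $S_{R+1}$ are $\epsilon$-separated. On such configurations $j_{R+1}$ is bounded below, by \As{H1}(3). Hence $\kappa_\epsilon u$ has finite energy for the Campbell measure of any homogeneous Poisson process.

We displace all particles independently according to $\eta_\varrho$, $\varrho<1$, and take the mean of $\kappa_\epsilon u$. The resulting function is smooth as in the first paragraph, and it converges a.e.\ to $\kappa_\epsilon u$ as $\varrho\to0$. By Jensen's inequality and the invariance of the Poisson process under displacements, its Poisson energy is bounded in $\varrho$. By \As{H1}(1), on a bounded region $\mu$ is at most a constant multiple of a Poisson process. Hence $(*)$ applies.

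\smallskip\noindent
\emph{Step 2. Conditional expectations.}
We may assume $|G|\le1$. Let $\nu$ be the restriction of $\muone$ to $\{|x|<1\}$, which is a probability measure, and let $G_R=E[G|\F_R]$. By \eqref{:4f}, \eqref{:4g} and \As{H1}(3), $G_R$ is in $H^1_{\rm loc}$ on each sector of $S_R$, and
\[
\nabla_yG_R=E[\omega_y|\F_R]+\Cov(G,\dlog(y)|\F_R)\qquad(y\in S_R).
\]
We set $\nabla_yG_R=0$ for $y\notin S_R$. We claim that the field $L^{-1}\int_L^{2L}\nabla G_R\,dR$ is bounded in $L^2(\nu)$ as $L\to\infty$.

The terms $E[\omega_y|\F_R]$ contribute at most $\|\omega\|_{L^2}$. For the covariance, let $\ell=2^n$ and
\[
Z_n(y)=\frac1L\int_L^{2L}1_{\{|y|<R\}}\Cov(G,b_n(y)|\F_R)\,dR.
\]
The integrand vanishes unless $R-\ell\le|y|<R$. In that case $b_n(y)$ is $\F_{R+\ell}$-measurable. Using Schwarz's inequality twice, we obtain
\[
\sum_y|Z_n(y)|^2\le\frac{\ell\wedge L}{L^2}\int_L^{2L}V_RH_R\,dR,
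\]
where
\[
V_R=\Var(G_{R+\ell}|\F_R)\le1,\qquad H_R=\sum_{R-\ell\le|y|<R}E[|b_n(y)|^2|\F_R].
\]
For $n=0$, \As{H1}(1) gives $\nu(H_R)\le CL$, and hence $\|Z_0\|_{L^2(\nu)}\le C$.

Let $n\ge1$. The annulus in $H_R$ is covered by $CL(\ell\wedge L)$ unit discs. From \eqref{:4e} and the inequalities of Minkowski and H\"older, we have $\|H_R\|_{L^2(\nu)}\le CL(\ell\wedge L)\ell^{-2}$. Since $\nu(V_R)=\nu(G_{R+\ell}^2)-\nu(G_R^2)$, we have $\int_L^{2L}\nu(V_R)dR\le\ell\wedge L$. Because $V_R\le1$, it follows that $\int_L^{2L}\|V_R\|_{L^2(\nu)}dR\le\{L(\ell\wedge L)\}^{1/2}$. Therefore
\[
\|Z_n\|_{L^2(\nu)}^2\le C\min\{(\ell/L)^{1/2},(L/\ell)^2\}.
\]
The square roots of these bounds are summable over $n$, uniformly in $L$. This proves the claim.

\smallskip\noindent
\emph{Step 3. Averaging over the radius.}
The function $G_R$ jumps when a particle crosses $\partial S_R$. We show that $\tilde G_L=L^{-1}\int_L^{2L}G_R\,dR$ is in $H^1_{\rm loc}$ on the sectors of all large discs, and that
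\begin{align}\label{:4h}
\Big|\nabla_y\tilde G_L-\frac1L\int_L^{2L}\nabla_yG_R\,dR\Big|\le\frac2L\,1_{\{L\le|y|\le2L\}}.
\end{align}
Take a smooth nondecreasing function $h$ with $h=0$ on $(-\infty,1]$ and $h=1$ on $[2,\infty)$. Keep each particle $y$ independently with probability $h((R-|y|)/\epsilon)$. Evaluate $G_R$ at the configuration of the kept particles, and average over this choice and over $R\in[L,2L]$. The result is in $H^1_{\rm loc}$, and it converges boundedly to $\tilde G_L$ as $\epsilon\to0$.

The term of its $y$-derivative that falls on $h$ is bounded by $2L^{-1}\int h'=2/L$. It vanishes unless $L-2\epsilon\le|y|\le2L$. The term that falls on $G_R$ converges in $L^1_{\rm loc}$ to $L^{-1}\int\nabla_yG_R\,dR$, by dominated convergence. The domination holds because $\int_L^{2L}\nu(|\nabla G_R|^2)dR<\infty$ and $j_R\ge j_{2L}>0$. This proves \eqref{:4h}.

The right-hand side of \eqref{:4h} concerns $O(L^2)$ particles on average, so it is bounded in $L^2(\nu)$. By Step 2, $\nabla\tilde G_L$ is bounded in $L^2(\nu)$. By Step 1, $\tilde G_L$ is admissible. Finally, $\tilde G_L\to G$ a.e.\ by the martingale convergence theorem, and $(*)$ completes the proof.
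\end{proof}

\subsection{The lower bound}
For a $1$-tagged function $F\in\mathcal D^N$ and $a\in\Lambda$, let $\mathsf m(a)$ be a median of $F(\iota(a),\sss)$, where $\iota(a)$ is the particle nearest to $a$. We set
\[
\varepsilon_\ell(a)^2=\frac1N+E^N\sum_{x\in\sss\cap B(a,10\ell)}|\nabla F(x,\sss)|^2.
\]
Then
\begin{align}\label{:4i}
\sum_{a\in\Lambda}\varepsilon_\ell(a)^2\le C\ell^2(1+Q^N(F)).
\end{align}

\begin{lem}\label{l:43}
For each $\epsilon>0$ and each sufficiently large $\ell$ there is $M$ with the following property. For all large $N$, all $a\in\Lambda$ and all $F$, with probability at least $1-\epsilon$ the disc $B(a,3\ell)$ contains a particle, and
\[
|F(x,\sss)-\mathsf m(a)|\le2M\varepsilon_\ell(a)\qquad\text{for all }x\in\sss\cap B(a,4\ell).
\]
\end{lem}

\begin{proof}
We write $\varepsilon=\varepsilon_\ell(a)$. We apply Lemma~\ref{l:31} with $k=8$, $\Lambda'=\{a\}$ and $i=1$, sum over $j$, and multiply by $N$. This gives
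\[
E^N\Big[\sum_{x,y\in\sss\cap B(a,8\ell)}|F(x,\sss)-F(y,\sss)|^2;\ a\text{ is $(8,\ell)$-regular}\Big]\le C_\ell\,\varepsilon^2.
\]
Let $\Omega$ be the event that $a$ is $(8,\ell)$-regular and that $F(\cdot,\sss)$ oscillates by at most $M\varepsilon$ on $\sss\cap B(a,8\ell)$. By \eqref{:3c}, $\muN(\Omega^c)\le(\epsilon\wedge1)/4$ if first $\ell$ and then $M$ are large. On $\Omega$ we have $\iota(a)\in B(a,3\ell)$, by \eqref{:3b}.

Take $0\le\psi\le1$ with $\psi=1$ on $B(a,4\ell)$, $\psi=0$ off $B(a,8\ell)$, and $|\nabla\psi|\le1/\ell$. Consider the symmetric function
\[
g(\sss)=\max_{x\in\sss}\ \psi(x)\Big\{\Big(\frac{F(x,\sss)-\mathsf m(a)}{M\varepsilon}-1\Big)_+\wedge1\Big\}.
\]
It satisfies $\E^N(g)\le\ell^{-2}+M^{-2}$. It vanishes on $\Omega\cap\{F(\iota(a),\sss)\le\mathsf m(a)\}$, which has probability at least $1/4$. Hence \As{H2} gives
\[
\muN(g=1)\le E^Ng^2\le4\Var g\le C(\ell^{-2}+M^{-2}).
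\]
If $F(x,\sss)>\mathsf m(a)+2M\varepsilon$ for some $x\in B(a,4\ell)$, then $g=1$. The same argument applied to $-F$ completes the proof.
\end{proof}

\begin{prop}\label{l:44}
Let $F_N$ be $1$-tagged and uniformly bounded, with $Q^N(F_N)$ bounded. If $F_N$ converges weakly to $u$, then $u\in H^1(U)$ and
\[
\liminf_NQ^N(F_N)\ge\frac D2\int|\nabla u|^2d\upsilon.
\]
\end{prop}

\begin{proof}
We pass to subsequences freely. Let $\omega$ be the two-scale limit of $\rN\nabla F_N$. Fix $r<1$. All statements below concern the region $\{|x_1|<r\rN\}$.

\smallskip\noindent
\emph{Step 1. Centering.}
Let $f_N$ be the bilinear interpolation of the values $f_N(a/\rN)=\mathsf m(a)$, where the medians are those of $F_N$. We apply Lemma~\ref{l:43} with $\epsilon=1/8$ at two points with $|a-a'|\le2$. With positive probability, both bounds hold at a common particle. Hence
\begin{align}\label{:4j}
|\mathsf m(a)-\mathsf m(a')|\le C\{\varepsilon_{\ell_*}(a)+\varepsilon_{\ell_*}(a')\}
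\end{align}
for a fixed $\ell_*$. By \eqref{:4i}, $f_N$ is bounded in $H^1(S_r)$.

We claim that $\chi_N=\rN\{F_N-f_N(x_1/\rN)\}$ is tight. Given $\epsilon$, take $\ell\ge\ell_*$ and $M$ from Lemma~\ref{l:43}. By \eqref{:4i}, there is $M'$ such that $\varepsilon_\ell\le M'/\rN$ at all corners of all but $\epsilon N$ lattice squares. By \As{H1}(1), $x_1$ lies in one of the exceptional squares with probability $O(\epsilon)$.

In any other square, Lemma~\ref{l:43} and \eqref{:4j} give $|\chi_N(x,\sss)|\le C(1+M)M'$ for all of its particles, outside an event of probability $\epsilon$. By Schwarz's inequality, the expected number of its particles that violate this bound is $O(\sqrt\epsilon)$. We sum over the squares and divide by $N$. This proves the claim.

In particular, $F_N-f_N(x_1/\rN)\to0$ in probability. Hence $f_N\to u$ weakly in $H^1(S_r)$. By \eqref{:4a}, the two-scale limit of $\nabla\chi_N$ is $\omega-\overline{\nabla u}$.

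\smallskip\noindent
\emph{Step 2. Truncation.}
Let $G_N=(-M)\vee\chi_N\wedge M$, where $M$ is now a new parameter. Let $G$ and $\omega^M$ be the two-scale limits of $G_N$ and of $\nabla G_N=1_{\{|\chi_N|<M\}}\nabla\chi_N$. The fields $\omega^M$ are bounded in $L^2$. Since $\chi_N$ is tight, they converge weakly to $\omega-\overline{\nabla u}$ as $M\to\infty$.

Let $\varphi\in C_0^\infty(S_r)$, and define the stationary objects $G^\varphi=\int\varphi G\,d\upsilon$ and $\omega^\varphi=\int\varphi\,\omega^Md\upsilon$. We claim that they satisfy \eqref{:4f}.

To see this, integrate by parts under $\muNc$, testing $G_N$ against the translate of a test field $v$ by $a$. Then multiply by $\varphi(a/\rN)$ and integrate in $a$. By \eqref{:4c} and \eqref{:4d}, we can replace $\nabla_i\log p$ by $\sum_{q\le n}b_q(x_i)$, with an error that is $O(2^{-n})$ as $N\to\infty$. We can also replace $\varphi(a/\rN)$ by $\varphi(x_1/\rN)$, with an error $o(1)$. The $a$-integrals that remain are local and stationary. Letting $N\to\infty$ and then $n\to\infty$, we obtain \eqref{:4f}.

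Let $\psi\in C_0^\infty(S_1)$ with $\int\psi=1$. The function $\psi(x)G^\varphi$ has the weak gradient $\psi\,\omega^\varphi+G^\varphi\,\overline{\nabla\psi}$. We apply Proposition~\ref{l:42} to it. By stationarity and $\int\nabla\psi=0$, we obtain $E_0[J_e\cdot\omega^\varphi]=0$.

We let $M\to\infty$ and use \eqref{:2b}. Since $\varphi$ is arbitrary,
\[
E_0[J_e\cdot\omega]=D\,e\cdot\nabla u\qquad\text{a.e.\ in }S_r.
\]
Schwarz's inequality gives $E_0|\omega|^2\ge D|\nabla u|^2$. Finally, $\liminf Q^N(F_N)\ge\frac12\int E_0|\omega|^2d\upsilon$. We let $r\to1$ and recall that $D>0$.
\end{proof}

\subsection{Convergence of the semigroups}

\begin{prop}\label{l:45}
For $\varphi\in C(\Ub^m)$ and $t\ge0$, we have $\|T_t\varphi^N-(P_t\varphi)^N\|\to0$.
\end{prop}

\begin{proof}
Let $f$ be a Neumann eigenfunction of $-\frac D2\Delta$ with eigenvalue $e$, extended to an element of $C_0^\infty(\R^2)$. The function $u_N=(1+e)(1+A^N)^{-1}f^N$ is $1$-tagged and uniformly bounded. It minimizes
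\[
I_N(F)=Q^N(F)+\|F\|^2-2(1+e)\langle F,f^N\rangle.
\]
Similarly, $f$ minimizes $I(u)=\int\{\frac D2|\nabla u|^2+u^2-2(1+e)uf\}d\upsilon$ over $H^1(U)$.

Proposition~\ref{l:44} gives $\liminf_NI_N(u_N)\ge I(f)$. Lemma~\ref{l:41} gives $\lim_n\lim_NI_N(F_N^n)=I(f)$ for the functions \eqref{:4b}. Since $I_N$ is quadratic with minimizer $u_N$, we deduce that
\begin{align}\label{:4k}
\lim_n\limsup_N\big\{Q^N(u_N-F_N^n)+\|u_N-F_N^n\|^2\big\}=0.
\end{align}
In particular, $\|u_N-f^N\|\to0$ and $\|A^Nu_N-eu_N\|\to0$.

Now take eigenfunctions $f_1,\dots,f_m$ with eigenvalues $e_1,\dots,e_m$. Let $u^k$ be the function $u_N$ built from $f_k$, with $x_k$ as the tagged particle. For $k\ne l$, the gradients of the corresponding functions \eqref{:4b} involve disjoint sets of particles unless $|x_k-x_l|\le C_n$. The probability of the latter event tends to zero, and $\rN\nabla F_N^n$ is bounded in $L^4$. Thus \eqref{:4k} gives $NE^N|\nabla u^k\cdot\nabla u^l|\to0$.

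Let $W=\prod_ku^k$ and $e=\sum_ke_k$. For bounded $H\in\mathcal D^N$, the Leibniz rule gives
\begin{align*}
Q^N(W,H)&=\sum_kQ^N\Big(u^k,H\prod_{l\ne k}u^l\Big)-\frac N2\sum_{k\ne l}E^N\Big[H\,\nabla u^k\cdot\nabla u^l\prod_{q\ne k,l}u^q\Big]\\
&=e\langle W,H\rangle+o(1)\|H\|_\infty.
\end{align*}
We take $H=T_sH_0$ with $|H_0|\le1$ and integrate in $s$. This shows that $T_tW-e^{-te}W\to0$ in $L^1$, and by boundedness also in $L^2$.

The proposition is thus proved for $\varphi=f_1\otimes\dots\otimes f_m$. These products span a dense subspace of $L^2(\upsilon^m)$. Both semigroups are contractions, and $\|\varphi^N\|\to\|\varphi\|_{L^2(\upsilon^m)}$. The general case follows.
\end{proof}

\section{Proofs of Theorems \ref{l:21} and \ref{l:23}}\label{s:5}

Let $\mathbf Y^{N,m}=(Y^{N,1},\dots,Y^{N,m})$.

\begin{lem}\label{l:51}
Let $H_N$ be $m$-tagged probability densities with $\|H_N\|_*$ bounded, and start \eqref{:1a} from $H_N\muNc$. Suppose that $\mathbf Y_0^{N,m}$ converges in law to a distribution on $\Ub^m$. Then $\mathbf Y^{N,m}$ converges in law in $C([0,\infty);(\R^2)^m)$ to the reflecting Brownian motions with this initial distribution.
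\end{lem}

\begin{proof}
Under the stationary law, the Lyons--Zheng decomposition \cite[Theorem 5.7.1]{FOT} writes the increments of $\mathbf Y^{N,m}$ as the mean of the increments of a forward and a backward standard Brownian motion. Hence the stationary processes are tight, and they satisfy
\[
P\Big(\sup_{s\le h}|\mathbf Y_s^{N,m}-\mathbf Y_0^{N,m}|>r\Big)\le Ce^{-cr^2/h}.
\]

Now start from $H_N\muNc$. By Proposition~\ref{l:34}\,(3), the law of the process after time $t$ has a density with respect to the stationary law, with $L^2$-norm at most $C(1+t^{-6m})$. This gives tightness on $[t,\infty)$ for each $t>0$. By Schwarz's inequality it also gives
\[
P\Big(\sup_{2^{-n}\le s\le2^{-n+1}}|\mathbf Y_s^{N,m}-\mathbf Y_{2^{-n}}^{N,m}|>2^{-n/4}\Big)\le C2^{6mn}\exp(-c2^{n/2}).
\]
This bound is summable in $n$ and uniform in $N$. Hence $\mathbf Y^{N,m}$ is tight on $[0,\infty)$. Every limit point $\mathbf Y$ takes values in $\Ub^m$.

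Let $0<s<t_1<\dots<t_n$ and $\varphi_0,\dots,\varphi_n\in C(\Ub^m)$. By the Markov property and symmetry, the expectation of $\varphi_0^N(\mathbf X_0^N)\prod_k\varphi_k^N(\mathbf X^N_{Nt_k})$ equals
\[
\big\langle T_s(H_N\varphi_0^N),\ T_{t_1-s}\big(\varphi_1^NT_{t_2-t_1}(\varphi_2^N\cdots)\big)\big\rangle.
\]
The first entry is bounded in $L^2$, by Proposition~\ref{l:34}\,(3). By Proposition~\ref{l:45}, the second entry differs by $o(1)$ in $L^2$ from $\psi_s^N$, where $\psi_s=P_{t_1-s}(\varphi_1P_{t_2-t_1}(\varphi_2\cdots))$. Therefore
\[
E\Big[\varphi_0(\mathbf Y_0)\prod_k\varphi_k(\mathbf Y_{t_k})\Big]=E[\varphi_0(\mathbf Y_0)\psi_s(\mathbf Y_s)].
\]
As $s\to0$, we have $\psi_s\to\psi_0$ uniformly. This identifies the law of $\mathbf Y$.
\end{proof}

\noindent{\em Proof of Theorem~\ref{l:21}.}
The bounds on $D$ are in Lemma~\ref{l:41}. Suppose that the convergence fails. Replacing $\Phi$ by $-\Phi$ if necessary and passing to a subsequence, we find $\epsilon>0$ and events $\mathsf U_N$ of unlabeled configurations such that $\muN(\mathsf U_N)\ge\epsilon$. On $\mathsf U_N$, the difference in the theorem exceeds $\epsilon$ for some $m$-tuple of particles. By \As{H3}(3), we may also assume that $\max_i|x_i|\le\rN+c_0\sqrt{\log N}$ on $\mathsf U_N$.

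Sample $\sss$ from $\muN(\cdot|\mathsf U_N)$. Give the labels $1,\dots,m$ to the first such $m$-tuple in lexicographic order, and label the other particles uniformly at random. The resulting law is $H_N\muNc$, where $H_N$ is $m$-tagged and $\Pi H_N=1_{\mathsf U_N}/\muN(\mathsf U_N)$. Hence $\|H_N\|_*\le\epsilon^{-1/2}$.

Along a further subsequence, Lemma~\ref{l:51} applies. Since $\mathbf y\mapsto E^D_{\mathbf y}[\Phi]$ is continuous, the mean of the difference under $H_N\muNc$ tends to zero. This is a contradiction.
\qed

\medskip
\noindent{\em Proof of Corollary~\ref{l:22}.}
Expand the square. The diagonal terms contribute $O(1/N)$. For the other terms, apply Theorem~\ref{l:21} with $m=2$ and
\[
\Phi(w)=\prod_{k=1}^2\{\varphi(w_t^k)-P_t\varphi(\mathfrak p(w_0^k))\}.
\]
This function satisfies $E^D_{\mathbf y}[\Phi]=0$ for all $\mathbf y$.
\qed

\medskip
\noindent{\em Proof of Theorem~\ref{l:23}.}
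If $e\in\Sigma$, then $P_1\varphi=\exp(-e)\varphi$ for some $m$ and some nonzero $\varphi\in C(\Ub^m)$. By Proposition~\ref{l:45} and the spectral theorem, $\dist(e,\operatorname{spec}A^N)\to0$.

Conversely, let $e_N\in\operatorname{spec}A^N$ converge to $e$ along a subsequence. The spectral subspace of $A^N$ for $[e_N-1/N,e_N+1/N]$ is nonzero and invariant under permutations of the labels. Hence it contains an irreducible representation of $\mathfrak S_N$. Let $n_1$ be the length of its first row.

On this representation $\mathcal T$ is a scalar $\theta$. By \eqref{:3f} and Proposition~\ref{l:34}\,(2),
\[
\frac{N-n_1}2\le\theta\le C(e+1).
\]
Thus $n_1\ge N-m$ for some $m$ independent of $N$. By the branching rule, the representation contains a unit vector $F_N$ fixed by $\mathfrak S_{N-m}$. This vector is an $m$-tagged function.

Along a subsequence, $F_N$ converges weakly to some $f$, and $f\ne0$ by Proposition~\ref{l:34}\,(4). For $\varphi\in C(\Ub^m)$, Proposition~\ref{l:45} gives
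\[
\int f\,P_1\varphi\,d\upsilon^m=\lim_N\langle T_1F_N,\varphi^N\rangle=\exp(-e)\int f\varphi\,d\upsilon^m.
\]
Hence $e\in\Sigma$.

The least positive element of $\Sigma$ is $Dj^2/2$. By the first paragraph, $\limsup N\gamma_N\le Dj^2/2$. By Proposition~\ref{l:34}\,(1), $\liminf N\gamma_N>0$. All limit points of $N\gamma_N$ belong to $\Sigma$, and \eqref{:1e} follows.
\qed

\section{Example: the Ginibre interacting Brownian motion}\label{s:6}

In this section we prove Theorem~\ref{l:24}. Let $\beta=2$. Then $\muN$ is determinantal with the projection kernel
\[
\mathsf K_N(x,y)=\frac1\pi e^{-(|x|^2+|y|^2)/2}\sum_{k<N}\frac{(x\bar y)^k}{k!}.
\]
The Ginibre point process $\mu$ has the kernel $\mathsf K=\mathsf K_\infty$, and it is translation and rotation invariant. We refer to \cite{HKPV} for these facts, and for Kostlan's theorem: under $\muN$, the set $\{|x_i|^2\}$ has the law of independent Gamma variables $\Gamma_1,\dots,\Gamma_N$ with parameters $1,\dots,N$. Below, $Z_r$ denotes a Poisson variable with mean $r^2$.

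\medskip\noindent
{\em Proof of \As{H1}.}
The kernel $\mathsf K-\mathsf K_N$ is positive semidefinite. Hence $\rho^{N,n}\le\rho^n$. The inequalities of Hadamard and Fischer give $\rho^n\le\pi^{-n}$ and $\rho^n\le\pi^{-n}(1-e^{-|x_1-x_2|^2})$. This proves (1).

We have $\pi(\mathsf K-\mathsf K_N)(x,x)=P(Z_{|x|}\ge N)$, which tends to zero uniformly for $|x|\le r\rN$. Schwarz's inequality gives the same convergence off the diagonal, and (2) follows.

The restriction $\mathsf K^R$ of $\mathsf K$ to $S_R$ is of trace class, with eigenvalues $P(\Gamma_k\le R^2)<1$. The Janossy density is $\det(1-\mathsf K^R)\det[\mathsf L(x_i,x_j)]$, where $\mathsf L=\mathsf K^R(1-\mathsf K^R)^{-1}\ge\mathsf K^R$. It is continuous and at least $\det(1-\mathsf K^R)\rho^n$. Moreover $\rho^n>0$ at distinct points, because the functions $\mathsf K(\cdot,x_i)$ are linearly independent. This proves (3).

\medskip\noindent
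{\em Proof of \As{H2}.}
By \cite[Theorem II]{Su}, or \cite[Theorem 1.1]{Ch}, $\Var F\le\E^N(F)$ for all $N$ and all symmetric $F$ in the closure of the smooth compactly supported functions. This is \As{H2} with $C=1$.

\medskip\noindent
{\em Proof of \As{H3}.}
By Kostlan's theorem, $E^N\sss(S_r)=E[Z_r\wedge N]$. By Newton's theorem, the mean of $K*(\sss-\sigma_N)$ at a point of modulus $r$ has modulus
\[
r^{-1}\big|E[Z_r\wedge N]-r^2\wedge N\big|.
\]
This is at most $r^{-1}E|Z_r-r^2|\le1$ for all $r$. For $r\le\rN$ it is also at most $rP(Z_r\ge N)$. Convolution with $\eta_\ell$ gives (1), together with the bound
\begin{align}\label{:6a}
|E^N\EE_\ell(x)|\le1\qquad(x\in\R^2).
\end{align}

Condition (3) holds with $c_0=1$. Indeed, the probability in question is at most $NP(\Gamma_N>N+2\sqrt{N\log N})$, which tends to zero by Chernoff's bound.

For (2), we use an exponential moment bound of the type in \cite{BD}. Let $f$ be real, bounded and Lipschitz, and set $\Xi(t)=\log E^N\exp(t\int f\,d\sss)$. Let $\mathsf M$ be the multiplication by $e^{tf/2}$. The tilted measure is determinantal, and its kernel is the orthogonal projection $\mathsf P_t$ onto the range of $\mathsf M\mathsf K_N$. Hence $\Xi''(t)=\|(1-\mathsf P_t)f\mathsf P_t\|_{\rm HS}^2$.

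We have $\mathsf P_t=\mathsf M\mathsf K_N\mathsf M^{-1}\mathsf P_t$ and $(1-\mathsf P_t)\mathsf M\mathsf K_N=0$. Since $f$ commutes with $\mathsf M$,
\[
(1-\mathsf P_t)f\mathsf P_t=(1-\mathsf P_t)\mathsf M\,(1-\mathsf K_N)f\mathsf K_N\,\mathsf M^{-1}\mathsf P_t.
\]
Together with \As{H2} and $\rho^{N,1}\le1/\pi$, this gives
\begin{align}\label{:6b}
\Xi''(t)\le e^{2|t|\|f\|_\infty}\,\Xi''(0)\le\frac{e^{2|t|\|f\|_\infty}}{2\pi}\int|\nabla f|^2dx.
\end{align}

We apply \eqref{:6b} to the components of $\ell^{1+|\alpha|}\partial^\alpha K_\ell(x-\cdot)$ with $|\alpha|\le3$. By scaling, their uniform norms and Dirichlet integrals are bounded independently of $\ell$ and $x$. Hence the centered variables $\ell^{1+|\alpha|}\partial^\alpha(\EE_\ell-E^N\EE_\ell)(x)$ have exponential moments of every order, uniformly in $\ell$, $x$ and $N$.

By Sobolev's inequality on $B(a,\ell)$, the variable $\ell\sup_{B(a,\ell)}|\EE_\ell-E^N\EE_\ell|$ is at most a constant times the average of their moduli over $\alpha$ and $x\in B(a,\ell)$. By Jensen's inequality, it also has exponential moments of every order, uniformly in $\ell$, $a$ and $N$. From this and \eqref{:6a}, for every $t>0$ and $\ell\ge2/\epsilon$,
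\[
\muN\Big(\sup_{B(a,\ell)}|\EE_\ell|>\epsilon\ell\Big)\le C_t\,e^{-t\epsilon\ell^2/2}.
\]
Taking $t>2M/\epsilon$, we obtain (2). This completes the proof of Theorem~\ref{l:24}.
\qed

\begin{thebibliography}{99}

\bibitem{Al} G. Allaire, Homogenization and two-scale convergence, SIAM J. Math. Anal. 23 (1992), 1482--1518.

\bibitem{ADS} S. Andres, J.-D. Deuschel and M. Slowik, Invariance principle for the random conductance model in a degenerate ergodic environment, Ann. Probab. 43 (2015), 1866--1891.

\bibitem{BCF} F. Bolley, D. Chafa\"i and J. Fontbona, Dynamics of a planar Coulomb gas, Ann. Appl. Probab. 28 (2018), 3152--3183.

\bibitem{BD} J. Breuer and M. Duits, The Nevai condition and a local law of large numbers for orthogonal polynomial ensembles, Adv. Math. 265 (2014), 441--484.

\bibitem{Ch} D. Chafa\"i, An optimal Poincar\'e inequality for the complex Ginibre log-gas, arXiv:2608.19358.

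\bibitem{DFGW} A. De Masi, P. A. Ferrari, S. Goldstein and W. D. Wick, An invariance principle for reversible Markov processes. Applications to random motions in random environments, J. Statist. Phys. 55 (1989), 787--855.

\bibitem{DSC} P. Diaconis and L. Saloff-Coste, Comparison techniques for random walk on finite groups, Ann. Probab. 21 (1993), 2131--2156.

\bibitem{DS} P. Diaconis and M. Shahshahani, Generating a random permutation with random transpositions, Z. Wahrsch. Verw. Gebiete 57 (1981), 159--179.

\bibitem{FOT} M. Fukushima, Y. Oshima and M. Takeda, Dirichlet Forms and Symmetric Markov Processes, 2nd ed., de Gruyter, 2011.

\bibitem{GGM} A. Giunti, C. Gu and J.-C. Mourrat, Quantitative homogenization of interacting particle systems, Ann. Probab. 50 (2022), 1885--1946.

\bibitem{HS} R. A. Holley and D. W. Stroock, In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state, Comm. Math. Phys. 55 (1977), 37--45.

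\bibitem{HKPV} J. B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag, Zeros of Gaussian Analytic Functions and Determinantal Point Processes, Amer. Math. Soc., 2009.

\bibitem{J} M. Jara, Finite-dimensional approximation for the diffusion coefficient in the simple exclusion process, Ann. Probab. 34 (2006), 2365--2381.

\bibitem{KO} Y. Kawamoto and H. Osada, Finite-particle approximations for interacting Brownian particles with logarithmic potentials, J. Math. Soc. Japan 70 (2018), 921--952.

\bibitem{KOT} Y. Kawamoto, H. Osada and H. Tanemura, Uniqueness of Dirichlet forms related to infinite systems of interacting Brownian motions, Potential Anal. 55 (2021), 639--676.

\bibitem{KV} C. Kipnis and S. R. S. Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions, Comm. Math. Phys. 104 (1986), 1--19.

\bibitem{LOV} C. Landim, S. Olla and S. R. S. Varadhan, Finite-dimensional approximation of the self-diffusion coefficient for the exclusion process, Ann. Probab. 30 (2002), 483--508.

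\bibitem{O98} H. Osada, Positivity of the self-diffusion matrix of interacting Brownian particles with hard core, Probab. Theory Related Fields 112 (1998), 53--90.

\bibitem{O21} H. Osada, Ginibre interacting Brownian motion in infinite dimensions is sub-diffusive, arXiv:2109.14833.

\bibitem{OO} H. Osada and S. Osada, Infinite-dimensional stochastic differential equations for Coulomb random point fields, arXiv:2508.21658.

\bibitem{Q} J. Quastel, Diffusion of color in the simple exclusion process, Comm. Pure Appl. Math. 45 (1992), 623--679.

\bibitem{Sp} H. Spohn, Tracer diffusion in lattice gases, J. Statist. Phys. 59 (1990), 1227--1239.

\bibitem{Su} K. Suzuki, Spectral gap for unlabelled Ginibre interacting Brownian motion, arXiv:2608.17437.

\end{thebibliography}

\end{document}
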